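\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=3cm]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newtheorem{rem}[theorem]{Remark}
\newtheoremstyle{citing}{}{}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citingthm}{}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\DeclareMathOperator{\intr}{int}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title{Scalable manifolds are quasiregularly elliptic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A closed $n$-manifold can receive a nonconstant quasiregular map from $\RR^n$ only if its real cohomology ring embeds in the exterior algebra of $\RR^n$. Above dimension four, however, few such maps have been constructed. We prove that for simply connected formal manifolds this condition is also sufficient. Hence Gromov's two notions of ellipticity agree for these manifolds, and the simply connected quasiregularly elliptic manifolds of dimensions 5 and 6 are completely determined.

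The proof rests on a deformation theorem, due to Edmonds when $n=3$: for $n\ge3$, a map between closed oriented PL $n$-manifolds which is onto on $\pi_1$ and has degree at least $n$ is homotopic to a branched covering. The bound on the degree is sharp. We limit the singularities over each point of the target by the codimension of its stratum, and then build the covering one stratum at a time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Among closed oriented surfaces, only the sphere and the torus receive nonconstant holomorphic maps from the plane. In higher dimensions conformal maps are too rigid to make an interesting distinction of this kind, and one uses maps of bounded distortion instead. A good deal is known about obstructions to such maps. Much less is known about how to produce them, because the Jacobian is not allowed to change sign, and homotopy theory gives no control over this sign. The following question goes back to Gromov~\cite{Gr81,Gr99}.

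\begin{question}\label{q:main}
Which closed simply connected $n$-manifolds receive a nonconstant map of bounded distortion from $\RR^n$?
\end{question}

We need some terminology. Let $N$ be a closed, connected, oriented Riemannian $n$-manifold. None of the following properties depends on its metric.

\begin{definition}
A continuous map $f\colon\RR^n\to N$ of class $W^{1,n}_{\mathrm{loc}}$ is \emph{quasiregular} if $\|Df\|^n\le K\det Df$ almost everywhere, for some constant $K$. It has \emph{bounded length distortion} if it is Lipschitz and $\det Df\ge c>0$ almost everywhere. The manifold $N$ is \emph{quasiregularly elliptic} if there is a nonconstant quasiregular map $\RR^n\to N$.
\end{definition}

\begin{definition}
The manifold $N$ is \emph{elliptic} if there is a Lipschitz map $f\colon\RR^n\to N$ with
\[
\limsup_{r\to\infty}\;r^{-n}\int_{B(0,r)}f^*\vol_N>0.
\]
\end{definition}

Each kind of ellipticity implies that
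\begin{equation}\label{eq:emb}
H^*(N;\RR)\text{ embeds in }\textstyle\bigwedge^*\RR^n\text{ as a graded algebra.}
\end{equation}
This was proved for quasiregularly elliptic manifolds by Heikkil\"a and Pankka~\cite{HP}, and for elliptic manifolds by Berdnikov, Guth and Manin~\cite{BGM}. Gromov~\cite{Gr99} suggested that the two notions are related, and Manin and Prywes~\cite{MP} record their equivalence for closed manifolds as an open problem. So Question~\ref{q:main} takes a concrete form.

\begin{question}\label{q:concrete}
When is \eqref{eq:emb} sufficient for quasiregular ellipticity? Are the elliptic closed manifolds the same as the quasiregularly elliptic ones?
\end{question}

Our first result answers both parts for simply connected manifolds which are \emph{formal}, meaning that their algebra of differential forms is quasi-isomorphic to its cohomology.

\begin{citingthm}[Theorem~\ref{thm:elliptic}]
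For a closed, simply connected, formal manifold $N$ of dimension $n\ge3$, the following are equivalent:
\begin{enumerate}
\item $N$ is quasiregularly elliptic;
\item $N$ is elliptic;
\item $N$ receives a map of bounded length distortion from $\RR^n$;
\item $H^*(N;\RR)$ embeds in $\bigwedge^*\RR^n$.
\end{enumerate}
\end{citingthm}

The simply connected formal manifolds satisfying \eqref{eq:emb} are the \emph{scalable} manifolds of~\cite{BM,BGM}. Formality is automatic for simply connected manifolds of dimension at most 6, so Question~\ref{q:main} is completely answered in these dimensions. Here are some explicit cases.

\begin{citingthm}[Corollary~\ref{cor:examples}]
A closed simply connected $5$-manifold is quasiregularly elliptic if and only if $b_2\le4$. All simply connected compact symmetric spaces and all simply connected rational homology spheres are quasiregularly elliptic.
\end{citingthm}

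The obstacle to proving such statements is topological, and it is already present for maps between closed manifolds: when can the folds of a map be removed by a homotopy? Edmonds~\cite{Ed79} showed that in dimension three it is enough for the map to be onto on $\pi_1$ and to have degree at least 3. Our second result extends this to all dimensions.

\begin{citingthm}[Theorem~\ref{thm:closed}]
Let $f\colon M\to N$ be a map between closed, connected, oriented PL manifolds of dimension $n\ge3$. If
\[
\deg f\ \ge\ n\,[\pi_1N:f_*\pi_1M],
\]
then $f$ is homotopic to a PL branched covering.
\end{citingthm}

The factor $n$ cannot be lowered: there are maps $T^n\to S^n$ of degree $n-1$, but no branched coverings of that degree~\cite{BE78}. For Theorem~\ref{thm:elliptic} it is essential that the bound does not grow with the complexity of the map. We will apply a relative version to large cubes in $\RR^n$, on which the degree may be a tiny fraction of the number of sheets.

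The method resembles Costantino and Thurston's proof that 3-manifolds efficiently bound 4-manifolds~\cite{CT}. They take a simplexwise linear map to the plane and perturb it transversely to the edges, until the singularities over a point are limited by codimension and not by the size of the triangulation. They then work over the strata of the target in order of increasing codimension, and check that the last holes to be filled are spheres. We use a similar scheme for maps with finite fibers in any dimension. None of their theorems is needed.

\subsection{Plan of the paper}

Section~\ref{sec:sketch} illustrates the construction on surfaces and serves only as motivation. Section~\ref{sec:stable} introduces stable branched coverings and two tools for working with them. Section~\ref{sec:ball} contains the main construction, which extends a branched covering over a single cell of the target. In Section~\ref{sec:deform} we assemble the cells to prove the deformation theorem and its relative version. Section~\ref{sec:elliptic} treats maps from $\RR^n$.

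\subsection{Related questions}

We do not settle Question~\ref{q:concrete} for all closed manifolds. A finite fundamental group is handled by passing to the universal cover, if that cover is formal. For infinite fundamental groups we have only the sufficient condition in Corollary~\ref{cor:torus}. For simply connected manifolds which are not formal, Theorem~\ref{thm:uniform} shows that a uniform version of ellipticity still implies quasiregular ellipticity, but we do not know whether such a manifold can be elliptic in either sense.

One may also ask for control of the branch set. Ours is a polyhedron of codimension two. In high dimensions it cannot always be made a locally flat submanifold~\cite{BE78}.

\subsection{Previous work}

Bounds on the Betti numbers of quasiregularly elliptic manifolds were found by Bonk and Heinonen~\cite{BH} and made sharp by Prywes~\cite{Pr}. On the constructive side, Rickman~\cite{Ri} found a branched covering of $\#^2(S^2\times S^2)$ by $T^4$. Piergallini and Zuddas~\cite{PZ21} determined which 4-manifolds are branched coverings of the standard connected sums. Together with~\cite{HP}, this lists the simply connected quasiregularly elliptic 4-manifolds up to homeomorphism. Theorem~\ref{thm:elliptic} applies to every smooth structure on these. We know of no earlier converse to \eqref{eq:emb} of this kind in any dimension above four.\footnote{Both \cite{PZ21} and Theorem~\ref{thm:closed} give a branched covering $T^4\to\#^3(S^2\times S^2)$, and so both are incompatible with the nonexistence statement in the earlier paper~\cite{PS}.}

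Theorems on extending a branched covering from the boundary were proved by Berstein and Edmonds~\cite{BE79} in dimension three and by Piergallini and Zuddas~\cite{PZ19} in dimension four. Pankka and Wu~\cite{PW} have results in the same spirit in all dimensions, for special boundary maps. The plan of reducing the deformation problem to an extension problem, by making the preimages of cells connected, follows Edmonds~\cite{Ed79}.

Several other ingredients are borrowed. Turning a negatively oriented simplex inside out is Alexander's device~\cite{Al}. Extending a branched covering over a 2-handle is due to Montesinos~\cite{Mo} and Edmonds~\cite{Ed78}. Lemma~\ref{lem:color} is the coloring lemma of Hatcher and Wahl~\cite{HW}. In Section~\ref{sec:deform} we use Hopf's cancellation of preimages of opposite sign (see~\cite{Ep}) and Stallings' folds~\cite{St}. The Lipschitz maps from which Section~\ref{sec:elliptic} starts come from Manin's shadowing principle~\cite{Ma}, which is used in a similar way in~\cite{BM,BGM}.

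\section{Branched coverings from stratified maps}
\label{sec:sketch}

Take a simplicial map $f\colon M\to N$ of positive degree $d$ between closed oriented surfaces, and look at the cell decomposition of $N$ dual to its triangulation. Over a vertex we see signed points, over an edge arcs and circles, and over a 2-cell a surface with boundary.

Suppose that all the points are positive, that there are no circles, and that the preimage of each 2-cell is connected. We can then map each arc homeomorphically to its edge. What remains is to extend a $d$-fold covering of the circle over a connected surface of unknown genus. This is possible with branch points as soon as $d\ge2$. Section~\ref{sec:deform} shows that in dimension at least three these suppositions can be arranged by a homotopy. The real work is the extension over a cell of dimension $n$, for which we will need $d\ge n$.

It is easy to find an extension with too many sheets, so the problem is to get rid of one. Consider a 3-fold simple branched covering $Z\to S^2$. Cut $S^2$ along a trivalent graph into $r$ small disks which have pairwise disjoint lifts. Cut these lifts out of $Z$ and assemble them into a copy of $S^2$. The edges of the holes in $Z$ can be sewn together in the same pattern. The result is a 2-fold covering, by the surface $Z$ with $r-1$ new handles.

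The same operation works in every dimension, provided that enough unbranched sheets lie over each stratum. That is the purpose of stability. The cost is always a collection of 1-handles, and from dimension three on these can be cancelled.

\section{Stable branched coverings}
\label{sec:stable}

Until Section~\ref{sec:elliptic}, manifolds are PL and oriented, and homeomorphisms are PL. We use the standard facts on regular neighborhoods, general position and handles in~\cite{RS}. For a simplex $\tau$ of a triangulation $K$, the \emph{dual cell} $\tau^*$ is the union of the simplices of the barycentric subdivision given by the chains $\sigma_0<\dots<\sigma_p$ with $\tau\le\sigma_0$. We write $I=[0,1]$.

\subsection{The defect}

\begin{definition}
A PL map is \emph{nondegenerate} if it embeds each simplex of some triangulation. A nondegenerate map between $n$-manifolds is \emph{positive} if it preserves the orientation of each $n$-simplex. A \emph{branched covering} is a positive map $f\colon X\to Y$ of compact manifolds, with $Y$ connected and $f^{-1}(\partial Y)=\partial X$.
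\end{definition}

When $Y$ is a sphere we also allow the source to be a \emph{pinched manifold}: a compact manifold together with the cone on its boundary. The cone point is denoted by $*$.

Make a branched covering $f$ simplicial. Off the codimension two skeleton it is an ordinary covering, of some degree $d$. The \emph{local degree} at $x$ is the number of $n$-simplices containing $x$ which lie over a given $n$-simplex containing $f(x)$; it is the same for each such simplex. The local degrees in a fiber add up to $d$. We call $x$ \emph{regular} if its local degree is 1, or equivalently if $f$ is a local homeomorphism at $x$.

\begin{definition}
The \emph{defect} $\delta_f(y)$ is $d$ minus the number of regular points over $y$. The \emph{branch set} is $\{\delta_f>0\}$. The covering is \emph{stable} if
\[
\dim\{y:\delta_f(y)\ge k\}\le n-k\qquad\text{for all }k\ge1,
\]
where a set of negative dimension is empty. Stability over an open subset of $Y$ is defined in the same way.
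\end{definition}

For simplicial $f$ the defect is constant on each open simplex $\tau$, and stability says that it is at most the codimension of $\tau$. A stable covering of a surface is a simple covering in the classical sense.

\begin{rem}\label{rem:glue}
Local degrees do not change when we restrict $f$ over $\partial Y$ or over a submanifold of codimension zero. So if $Y$ is a finite union of such submanifolds, and $f$ is stable over each, then $f$ is stable. Defects add under disjoint union of sources.
\end{rem}

\subsection{Colorings}

A \emph{coloring} of a complex by a set $E$ assigns elements of $E$ to the vertices so that adjacent vertices receive different elements.

\begin{lemma}[Hatcher--Wahl~\cite{HW}]\label{lem:color}
If $|E|\ge j+1$, every $E$-colored PL triangulation of $S^{j-1}$ extends to an $E$-colored PL triangulation of $D^j$ in which the boundary is a full subcomplex.
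\end{lemma}

\begin{proof}
For $j=0$ take one vertex of any color. For $j\ge1$, cone the sphere to a new vertex $p$ of some color $a$. For each boundary vertex $v$ of color $a$, the link $\lk v$ in the sphere is colored by $E\setminus\{a\}$. By induction it bounds a $(j-1)$-ball $B_v$ colored by $E\setminus\{a\}$, with full boundary. Replace the join of the edge $pv$ with $\lk v$ by the join of the two points $p,v$ with $B_v$. These are balls with the same boundary. Distinct vertices of color $a$ in the sphere are not adjacent, so the replacements do not interfere. No edge now has equal colors at its ends, and each simplex not in the boundary has an interior vertex.
\end{proof}

\subsection{Symmetric circles}

Let $g\colon Z\to S^m$ be a branched covering with branch set $B$, where $m\ge3$. A point of $B$ is \emph{simple} if near it $B$ is a locally flat submanifold of codimension two along which $\delta_g=2$. A circle in $Z$ is \emph{symmetric} if it is the union of two lifts of an embedded arc $\alpha$ whose ends are simple points and whose interior misses $B$.

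\begin{lemma}[cf.~\cite{Mo,Ed78}]\label{lem:handle}
Let $F\colon W\to S^m\times I$ be a branched covering, let $g$ be its restriction over the top boundary, and let $\gamma$ be a symmetric circle for $g$. Then, for some framing, $W$ with a $2$-handle attached along $\gamma$ is a branched covering of $S^m\times I$ of the same degree. The covering changes only over a small neighborhood of $\alpha\times\{1\}$, and the change preserves stability of the covering and of its top restriction.
\end{lemma}

\begin{proof}
Let $H=D^2\times D^{m-1}$, and let $\iota$ reflect one coordinate in each factor. Then $H/\iota$ is a ball, and $H\to H/\iota$ is a double covering branched in codimension two. The quotient of the attaching region $\partial D^2\times D^{m-1}$ is an $m$-ball containing two parallel flat branch disks, which are joined by the image of the attaching circle.

A regular neighborhood $D$ of $\alpha$, together with $D\cap B$ and $\alpha$, is homeomorphic to this model. The meridians of the two branch disks generate $\pi_1(D\setminus B)$, and each interchanges just the two sheets containing $\gamma$. Hence $g^{-1}(D)$ consists of the model double covering, with core $\gamma$, and some copies of $D$.

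Attach $H/\iota$ to the target along $D\times\{1\}$. In the source, attach $H$ along the double covering and a copy of $H/\iota$ along each copy of $D$. Attaching a ball along a ball in its boundary does not change a manifold, so the source and target are as stated. Over $H/\iota$, and over its boundary, the defect is 2 on a set of codimension two and 0 elsewhere. Now use Remark~\ref{rem:glue}.
\end{proof}

\section{Branched coverings of the ball}
\label{sec:ball}

This section proves the extension theorem on which everything else depends.

\begin{theorem}\label{thm:extend}
Let $X$ be a compact connected $n$-manifold, $n\ge2$. Every branched covering $g\colon\partial X\to S^{n-1}$ of degree at least $n$ extends to a branched covering $X\to D^n$.
\end{theorem}

The proof has six steps.
\begin{enumerate}
\item Given a stable covering of a sphere, cut the sphere into cells with disjoint lifts.
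\item Reglue these lifts into a separate sheet. This adds 1-handles to the source.
\item Cancel the 1-handles along symmetric circles.
\item Use this operation to fill stable coverings of spheres by stable coverings of balls.
\item Use the fillings, in order of increasing codimension, to make any covering stable.
\item Project $X$ to Euclidean space, make the projection a stable covering, and remove the surplus sheets.
\end{enumerate}
The first three steps prove the following proposition.

\begin{prop}\label{prop:remove}
Let $m\ge3$, and let $f\colon Z\to S^m$ be a branched covering of degree $d\ge m+1$.
\begin{enumerate}
\item[(a)] Suppose that $Z$ is a closed connected manifold and $f$ is stable. Let $W$ be $Z\times I$ with the interior of a ball removed from its interior. Then there is a stable branched covering $W\to S^m\times I$ which is $f$ over the bottom boundary. Over the top it is the disjoint union of a homeomorphism and a stable covering $f'\colon Z\to S^m$ of degree $d-1$.
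\item[(b)] Suppose that $Z$ is pinched, $Z\setminus\{*\}$ is connected, $f$ is stable away from $o=f(*)$, and some point over $o$ is regular. Then there is a branched covering $f'\colon Z\to S^m$ of degree $d-1$, stable away from $o$, which agrees with $f$ near all points of $f^{-1}(o)$ except one regular point.
\end{enumerate}
\end{prop}

We treat the two cases together. In case (b), statements about stability refer to the complement of $o$ or of $\{o\}\times I$, and nothing will be altered near the singular line $\{*\}\times I$.

\subsection{Choosing a sheet}

Make $f$ simplicial over a triangulation $K$ of $S^m$, with $o$ a vertex in case (b). For $\tau\in K$, let $E(\tau)$ be the set of simplices over $\tau$ whose interior points are regular. By stability,
\[
|E(\tau)|\ge d-(m-\dim\tau)\ge\dim\tau+1.
\]
For $\tau=o$ we have $|E(\tau)|\ge1$ by hypothesis. If $\rho<\tau$, each element of $E(\rho)$ is a face of exactly one simplex over $\tau$. This defines injections $E(\rho)\to E(\tau)$, compatible with composition.

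Retriangulate the simplices of $K$ in order of increasing dimension. When we reach $\tau$, its boundary is colored by $E(\tau)$ through these injections, and Lemma~\ref{lem:color} extends the colored triangulation over $\tau$. We obtain a triangulation $T$ of $S^m$. It lifts to a triangulation $\widetilde T$ of $Z$, which is simplicial because each $\partial\tau$ is full in $\tau$.

The color of a vertex $v$ of $T$ selects a regular lift $\tilde v$, which we call \emph{chosen}. No two chosen vertices are adjacent. Indeed, an edge joining them would lie in a simplex over some $\tau\in K$, and this simplex would be the color of both ends in $E(\tau)$.

Let $C_v$ and $\widetilde C_v$ be the dual cells of $v$ and $\tilde v$. The balls $\widetilde C_v$ are pairwise disjoint and consist of regular points, and $f$ maps $\widetilde C_v$ homeomorphically to $C_v$. Put
\[
R=\bigcup_v\widetilde C_v\subset Z,\qquad L=\bigcup_v\partial C_v\subset S^m.
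\]

\subsection{Cutting out the sheet}

Cut $Z\times[0,2]$ open along $\partial R\times(1,2]$. The inner and outer copies of $\partial R\times[1,2]$ meet along $\partial R\times\{1\}$, so together they form $\partial R\times J$ for an interval $J$. Identify $(x,u)$ with $(x',u)$ in $\partial R\times J$ whenever $f(x)=f(x')$. Call the result $W_0$. The map $f\times\mathrm{id}$ induces a nondegenerate map
\[
F_0\colon W_0\to S^m\times[0,2].
\]
At each level above 1, the balls $\widetilde C_v$ have been assembled into a copy of $S^m$. The rest of that level is the space $Z_1$ obtained from $Z\setminus\intr R$ by identifying boundary points with the same image. The image of $\partial R$ in $Z_1$ is a copy of $L$. Let $g\colon Z_1\to S^m$ be the induced map.

\begin{lemma}\label{lem:cobordism}
$W_0$ is a manifold, apart from the singular line in case \textup{(b)}. Fix a vertex $v_0$. Capping the boundary component $S^m$ with a ball gives $Z\times I$ with a $1$-handle attached for each $v\ne v_0$. As its belt sphere we may take the frontier $\Sigma_v\subset Z_1$ of any sufficiently thin regular neighborhood of $\widetilde C_v$ in $Z$.
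\end{lemma}

\begin{proof}
Near $\partial R\times[0,2]$, the cut manifold is the product of $\partial R$ with a rectangle slit from the top. Keeping its bottom and sides fixed, we can identify the slit rectangle with a rectangle that has a square $J\times I$ standing on its top edge, so that the two banks of the slit become $J\times\{1\}$. Thus the cut manifold is $Z\times[0,2]$ with $\partial R\times J\times I$ attached along a bicollar of $\partial R$ in $Z\times\{2\}$.

The identifications turn $\partial R\times I$ into the union $P$ of inner collars of all the cells $C_v$. This is $S^m$ with an open ball removed from each cell. Hence
\[
W_0\cong(Z\times[0,2])\cup(P\times J),
\]
where $\partial P\times J$ is glued to the bicollar. This is a manifold.

The capping ball meets $P\times J$ in one end $P$, so their union is a ball. This ball is attached to $Z\times\{2\}$ along disjoint $m$-balls, namely slight enlargements of the $\widetilde C_v$. The attachment at $v_0$ does not change the manifold, and each of the others is a 1-handle. The last assertion follows from uniqueness of regular neighborhoods of $\partial R$ in $Z\setminus\intr R$.
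\end{proof}

Along an $(m-1)$-cell of $L$ we have always glued together pieces lying over opposite sides of that cell. So the orientations match, $F_0$ is a branched covering of degree $d$, and $g$ is a branched covering of degree $d-1$.

\begin{lemma}
$F_0$ and $g$ are stable.
\end{lemma}

\begin{proof}
Let $y$ lie in the open $p$-simplex of the barycentric subdivision of $T$ given by $\sigma_0<\dots<\sigma_p$, and put $c=\dim\sigma_0$. Then $y$ lies in exactly $c+1$ of the cells $C_v$. Since $f$ is stable,
\[
\delta_f(y)+c\le m-\dim\sigma_p+\dim\sigma_0\le m-p.
\]
Below level 1, or if $c=0$, nothing has changed. Otherwise the gluing affects $c+1$ regular points over $y$. At level 1 they merge into one point. Above level 1 they give a regular point of the copy of $S^m$ and a point of $Z_1$ of local degree $c$. So the defect at $(y,t)$ is at most $m-p+1$ for $t=1$ and at most $m-p$ for $t\ne1$. These are the required bounds, both for $F_0$ and for $g$.
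\end{proof}

\subsection{Cancelling the handles}

Call a simplex of $\widetilde T$ \emph{idle} if it has no chosen vertex. Let $\Omega$ be the union of the open dual cells of the idle edges and idle triangles, with the $(m-2)$-skeleton of $\widetilde T$ removed. Then $\Omega\subset f^{-1}(L)\setminus R$, and $f(\Omega)$ misses the branch set of $f$.

We claim that $\Omega$ is path connected. The removed skeleton has codimension at least two in each dual cell, and the cell of a triangle lies in the boundary of the cell of each of its edges. So it is enough to join any two idle edges by a chain of idle triangles. An $m$-simplex has at most one chosen vertex. Its other vertices span a face of dimension at least $m-1\ge2$, so all its idle edges can be joined. Two $m$-simplices with a common $(m-1)$-face share an idle edge. Finally, any two $m$-simplices are connected through $(m-1)$-faces. This proves the claim.

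Each chosen vertex $\tilde v$ spans a triangle with some idle edge. The dual cell of this triangle lies in $\partial\widetilde C_v$. A general point of it can be reached from $\Omega$ along the dual cell of the idle edge. The image of this point has $\delta_f=0$ and $c=2$, so it is a simple point of the branch set of $g$.

For each $v\ne v_0$ we can therefore choose a PL path $\beta_v$ from such a point on $\partial\widetilde C_v$ to such a point on $\partial\widetilde C_{v_0}$, with its interior in $\Omega$. Give all the endpoints distinct images. Then short end segments of the paths have disjoint embedded images, which meet the branch set of $g$ only at the endpoints. Take the neighborhoods in Lemma~\ref{lem:cobordism} so thin that $\beta_v$ crosses $\Sigma_v$ and $\Sigma_{v_0}$ once each, transversely and within its end segments, and meets no other $\Sigma_w$.

Let $\beta'_v$ be the path $f\circ\beta_v$, regarded as a path in $L\subset Z_1$. It meets none of the spheres $\Sigma_w$. In $Z_1$, the paths $\beta_v$ and $\beta_v'$ are lifts of the same path under $g$, and they agree exactly at the two ends.

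Now perturb, keeping the end segments fixed. First move the $\beta'_v$ off the preimage of the branch set of $g$, which has codimension two. Then, using $m\ge3$, move their projections to disjoint embedded arcs, and lift this motion. The middle part of $\beta_v$ consists of regular points of $g$, so it follows any sufficiently small motion of its projection. We obtain symmetric circles $\gamma_v=\beta_v\cup\beta'_v$ over disjoint arcs, with the same intersections with the spheres as before.

Attach 2-handles along the $\gamma_v$ by Lemma~\ref{lem:handle}. The circle $\gamma_v$ crosses the belt sphere $\Sigma_v$ once and misses all other belt spheres. So, whatever the framings, the 2-handles cancel the 1-handles. The capped cobordism becomes $Z\times I$, and this proves Proposition~\ref{prop:remove}(a).

In case (b), the point $o$ lies in the interior of $C_o$. So $R$ contains only one point over $o$, the chosen one, and the arcs miss $o$. The regluing, the handle attachments and the cancellations all take place away from the other points over $o$. The top restriction, without its trivial sheet, is the map required in (b). \qed

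\subsection{Stable fillings of spheres}

\begin{lemma}\label{lem:balls}
Let $B$ be a finite disjoint union of $c$-balls, $c\ge2$. Every stable branched covering $g\colon\partial B\to S^{c-1}$ extends to a stable branched covering $B\to D^c$.
\end{lemma}

\begin{proof}
First let $B$ be a single ball, and let $d=\deg g$. Homeomorphisms of spheres extend by coning, so we may change $g$ by homeomorphisms of source and target.

For $c=2$, take $d$ copies of $D^2$ and $d-1$ disjoint arcs running from the boundary to interior points. Slit the $i$th and $(i+1)$st copies along the $i$th arc and reglue them crosswise. The result is a stable $d$-fold covering of a disk by a disk.

For $c=3$, the product of this covering with an interval is stable, and its boundary is a simple $d$-fold covering $S^2\to S^2$. By the theorem of L\"uroth, Clebsch and Hurwitz, two simple coverings of $S^2$ of the same degree by the same connected surface differ by homeomorphisms; see~\cite{BE79}.

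For $c\ge4$ we use induction on $d$. If $d\le c$, the cone on $g$ is stable. If $d>c$, put the covering of Proposition~\ref{prop:remove}(a), with $Z=S^{c-1}$, over a collar of $\partial D^c$. Over the remaining ball, fill in $f'$ by induction and fill in the trivial sheet by a homeomorphism. The source is $S^{c-1}\times I$ with one end capped, which is a ball.

For several balls, it suffices to combine stable extensions $G_1,G_2$ over complementary sets of components. Regard $D^c$ as a simplex, and choose linear triangulations $K_1,K_2$ so that $\delta_{G_i}$ is constant on the open simplices of $K_i$ and the boundary is full in $K_1$. A small generic motion of the interior vertices of $K_1$ gives a homeomorphism $h$, fixed on the boundary, with
\[
\dim(h\sigma_1\cap\sigma_2)\le\dim\sigma_1+\dim\sigma_2-c
\]
for all open simplices $\sigma_i\in K_i$ in the interior. On this intersection the defect of $hG_1\sqcup G_2$ is at most $(c-\dim\sigma_1)+(c-\dim\sigma_2)$, which is at most its codimension. On the boundary the defect is $\delta_g$. So $hG_1\sqcup G_2$ is stable.
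\end{proof}

\subsection{Stabilizing a covering}

The next lemma plays the part that the splitting of monkey saddles plays in~\cite{CT}.

\begin{lemma}\label{lem:stabilize}
Let $f\colon Z\to S^m$ be a branched covering, $m\ge2$.
\begin{enumerate}
\item[(a)] If $Z$ is a closed manifold, there is a branched covering $Z\times I\to S^m\times I$ which is $f$ at one end and is stable at the other.
\item[(b)] If $Z$ is pinched and $f$ is stable over a punctured neighborhood of $o=f(*)$, there is a branched covering $Z\to S^m$ which coincides with $f$ over a neighborhood of $o$ and is stable away from $o$.
\end{enumerate}
\end{lemma}

\begin{proof}
Make $f$ simplicial. Since $f$ is nondegenerate, $f^{-1}(\tau^*)$ is the disjoint union of the dual cells of the simplices over $\tau$. These are balls, unless $\tau=o$.

We replace $f\colon f^{-1}(\tau^*)\to\tau^*$ by a stable branched covering, by induction on $\dim\tau^*$. In dimensions 0 and 1 there is no branching, and we keep $f$. For a larger cell, the map already built over $\partial\tau^*$ is stable by Remark~\ref{rem:glue}, and Lemma~\ref{lem:balls} extends it. To join the old map to the new one, extend over the cells $\tau^*\times I$ in the same order, by coning in each component of $f^{-1}(\tau^*)\times I$. This proves (a).

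For (b), let $\tau>o$. On the open $p$-simplex of $\tau^*$ given by $\sigma_0<\dots<\sigma_p$, we have $\delta_f\le m-\dim\sigma_p\le\dim\tau^*-p$. So the restriction of $f$ over $\tau^*$ is already stable. We may therefore keep $f$ over all of $o^*$ and run the induction on the other cells.
\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem~\ref{thm:extend}]
For $n=2$, extend $g$ over a union of disks by Lemma~\ref{lem:balls}. Slitting two sheets along a small interior arc and regluing them crosswise adds a tube. There are at least two sheets, so we can make the surface connected and then give it any genus.

Let $n\ge3$. By Lemma~\ref{lem:stabilize}(a), used over a collar, we may assume that $g$ is stable. Identify the target ball with the closure of the complement of an $n$-simplex $\Delta\subset\RR^n$ in $S^n=\RR^n\cup\{\infty\}$.

By general position, $g$ extends to a map $X\to\RR^n$ which is linear and injective on each simplex of some triangulation. On each $n$-simplex whose orientation is reversed, replace it by a homeomorphism onto the complementary ball in $S^n$ with the same boundary values. The map is now positive.

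Choose $o\in\intr\Delta$ outside the image of the $(n-1)$-skeleton. Let $Z$ be $X$ together with the cone on $\partial X$, and map this cone to $\Delta$ by coning $g$ to $o$. We obtain a branched covering $Z\to S^n$ for which every point over $o$ except $*$ is regular. It is stable over a punctured neighborhood of $o$. By Lemma~\ref{lem:stabilize}(b) we can make it stable everywhere away from $o$.

The local degree at $*$ is $\deg g\ge n$. As long as there is another point over $o$, the total degree is at least $n+1$, and Proposition~\ref{prop:remove}(b) removes such a point. No new points over $o$ appear, as one sees by adding local degrees. In the end $*$ is the only point over $o$, and near it the map is still the cone on $g$. Delete the interiors of a small copy of $\Delta$ centered at $o$ and of its preimage. Up to collars, what is left is a branched covering $X\to D^n$ extending $g$.
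\end{proof}

\section{Deforming maps}
\label{sec:deform}

In this section $N$ is a closed connected $n$-manifold, $n\ge3$. Recall that a map $f\colon X\to N$ from a compact $n$-manifold has a degree at each point of $N\setminus f(\partial X)$. This degree is locally constant and is invariant under homotopies rel $\partial X$.

\begin{theorem}\label{thm:relative}
Let $X$ be a compact connected $n$-manifold, let $C$ be a closed collar of its possibly empty boundary, and let $X_0$ be the closure of $X\setminus C$. Let $f\colon X\to N$ be a continuous map which is onto on $\pi_1$ and positive on $C$. Suppose that $f|X_0$ has degree at least $n$ at every point of $N\setminus f(\partial X_0)$. Then $f$ is homotopic rel $\partial X$ to a positive map.
\end{theorem}

\subsection{Decompositions and tubes}

Let $K$ be a triangulation of $N$, and let $M$ be an $n$-manifold without boundary.

\begin{definition}
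A \emph{decomposition} of $M$ is a family of closed subpolyhedra $M_\tau$, $\tau\in K$, such that $M_\tau$ is a possibly empty manifold of dimension $n-\dim\tau$, the interiors of the $M_\tau$ partition $M$, and $\partial M_\tau=\bigcup_{\rho>\tau}M_\rho$. A map to $N$ is \emph{carried} by the decomposition if it sends each $M_\tau$ into $\tau^*$.
\end{definition}

The dual cells form a decomposition of $N$. Their preimages under any simplicial map $M\to N$ form a decomposition of $M$, by a theorem of Cohen~\cite{Co}. Since dual cells are contractible, induction over the pieces shows that a carried map on a subpolyhedron has a carried extension, unique up to homotopy rel that subpolyhedron.

Let $x\in\intr M_\tau$. The link of $x$ in $M_\tau$ is a sphere. For $\rho<\tau$, its link in $M_\rho$ is a ball, bounded by the union of its links in the smaller pieces. Let $x'$ be another such point, in the same or another decomposition. By repeated coning, a homeomorphism between the two spheres extends to a homeomorphism between the full links which preserves all the pieces. We call it a \emph{matching}. If $\dim\tau<n$, a matching can be given either orientation, since its orientation is determined by that on the smallest sphere.

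Fix orientations of the dual cells. Comparing $M$ with $N$ by orientation-preserving matchings, we orient each $M_\tau$. When $\dim\tau=n$, we instead give each point of $M_\tau$ the sign of its matchings with the point $\tau^*$. These orientations are compatible with passing to boundaries, since a matching identifies whole neighborhoods by coning.

\begin{lemma}\label{lem:tube}
Let $v$ be a vertex of a simplex $\tau\ne v$, and let $x,x'$ be distinct points of $\intr M_\tau$ in the same component of $M_v$. If $\dim\tau=n$, assume that their signs are opposite. Then the decomposition can be changed, in a small neighborhood of an arc from $x$ to $x'$ through $\intr M_v$, with the following effect.
\begin{enumerate}
\item $M_\tau$ undergoes connected sum at $x$ and $x'$. If $\dim\tau=n$, the two points disappear.
\item For $\rho<\tau$, $\rho\ne v$, the piece $M_\rho$ undergoes boundary connected sum at $x$ and $x'$.
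\item The components of $M_v$ neither split nor merge, and all other pieces are unchanged.
\end{enumerate}
A map carried by the old decomposition is homotopic, with support in this neighborhood, to a map carried by the new one.
\end{lemma}

\begin{proof}
Take small disjoint stars of $x$ and $x'$, and an orientation-reversing matching $\psi$ of their links. Choose an $(n-1)$-ball $\Delta$ in the interior of the link of $x$ in $M_v$. Join $\Delta$ to $\psi(\Delta)$ by a thickened arc in $\intr M_v$ outside the stars. Together with the stars it forms a ball $B$.

Let $D$ be the closure of the complement of $\Delta$ in the full link of $x$. Then $\partial B$ consists of $D$, $\psi(D)$, and an annulus in $\intr M_v$. Since $\psi$ reverses orientation, there is a homeomorphism $D\times I\to B$ which is the identity at one end and $\psi$ at the other. Use it to redefine the pieces inside $B$ as $(D\cap M_\rho)\times I$. This agrees with the old decomposition on $\partial B$, and (1) and (2) are immediate.

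From $M_v$ we have removed two small boundary balls and a neighborhood of an arc, which disconnects nothing since $n\ge3$. We have then attached a connected piece. This gives (3). Finally, replace the map on $B$ by a carried extension of its boundary values. Both maps send $B$ into the union of the cells $w^*$ for the vertices $w$ of $\tau$. This union is contractible, so the maps are homotopic rel $\partial B$.
\end{proof}

\subsection{Removing the folds}

\begin{proof}[Proof of Theorem~\ref{thm:relative}]
There are four steps: we make the map simplicial, connect the largest pieces, simplify the other pieces, and rebuild the map.

\medskip\noindent\textbf{Step 1.}
Let $\Sigma$ be the middle level of the collar. Triangulate $C$ and $N$ so that $f|C$ is simplicial, $\Sigma$ is a full subcomplex, and every simplex meeting $\Sigma$ lies in the interior of $C$. Let $K$ be the triangulation of $N$, and $K^1$ its 1-skeleton.

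Since $f$ is onto on $\pi_1$ and $n\ge3$, there is an embedding $s\colon K^1\to\intr X_0$ such that $f\circ s$ is homotopic to the inclusion. Extend the triangulation of $C$ over $X$ so that $s(K^1)$ is a subcomplex, subdividing $K^1$. After a homotopy rel $C$, the restriction of $f$ to $s(K^1)$ is a simplicial homotopy equivalence onto $K^1$. By relative simplicial approximation~\cite{Ze}, we can make $f$ simplicial everywhere, without changing it on $C\cup s(K^1)$. We get a decomposition of $M=\intr X$, with $M_\tau=M\cap f^{-1}(\tau^*)$.

For a vertex $a$ of $\Sigma$, the map $f$ is nondegenerate on the star of $a$. So the dual cell $a^*$ is a component of $M_{f(a)}$. These cells form a bicollar of $\Sigma$. Let $X_1$ be the closure of the component of its complement which contains $X_0$; if $X$ is closed, put $X_1=X$. Then $X_1$ is a compact connected manifold, and it is a union of components of the pieces $M_v$.

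Call a component of $M_\tau$ \emph{free} if its interior lies in $\intr X_1$. Call it \emph{fixed} if it lies in one of the cells $a^*$. Every component contained in $X_1$ is free or fixed, because a neighborhood of its interior is covered by the components of the $M_v$, $v\in\tau$, which contain it. A fixed component is a dual cell of $X$, and $f$ maps it to $\tau^*$ by a branched covering.

For an $n$-simplex $\sigma$, the free points of $M_\sigma$ include all those in $X_0$, and the others are positive. So their signs add up to at least $n$. We will apply Lemma~\ref{lem:tube} only to free components. This changes nothing outside $\intr X_1$ and preserves these sums.

\medskip\noindent\textbf{Step 2.}
Let $\Gamma$ be the graph whose vertices are the free components of the $M_v$ and whose edges are the free components of the $M_e$, for the vertices $v$ and edges $e$ of $K$. It is connected, since the remaining pieces have codimension at least two in $X_1$. The natural map $\Gamma\to K^1$ is onto on $\pi_1$, because $f|s(K^1)$ factors through it.

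Suppose that two edges of $\Gamma$ over the same edge $e$ have a common vertex. Lemma~\ref{lem:tube}, with $\tau=e$, identifies these edges and their other ends. This lowers the number of edges and keeps the map onto on $\pi_1$. After finitely many such folds, $\Gamma\to K^1$ is locally injective. A locally injective map of connected graphs which is onto on $\pi_1$ is injective~\cite{St}. So each $M_v$ now has just one free component, and Lemma~\ref{lem:tube} can be used to join any two free components of any piece.

\medskip\noindent\textbf{Step 3.}
For each $n$-simplex $\sigma$, cancel the negative free points of $M_\sigma$ against positive ones. At least $n$ free points remain.

For each $(n-1)$-simplex $\tau$, the free components of $M_\tau$ are now circles and at least one arc. Absorb the circles into an arc by connected sum. Both ends of each arc are positive points, so they lie over different ends of $\tau^*$.

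Finally, for $1\le\dim\tau\le n-2$, join the free components of $M_\tau$ into one. A move at $\tau$ affects only the pieces $M_\rho$ with $\rho\le\tau$, and it never disconnects a piece of dimension at least two. So no move undoes the earlier ones.

\medskip\noindent\textbf{Step 4.}
We define a branched covering onto $\tau^*$ on each component of $M_\tau$ in $X_1$, by induction on $c=\dim\tau^*$. On fixed components we keep $f$. For $c=0$ there is no choice, and for $c=1$ we map each free arc homeomorphically to $\tau^*$.

For $c\ge2$, let $Y$ be the free component. The maps already defined fit together to a branched covering $\partial Y\to\partial\tau^*$, by the compatibility of orientations. A vertex $\sigma^*$ of $\partial\tau^*$ has at least $n$ preimages, so the degree is at least $n\ge c$. Theorem~\ref{thm:extend} extends the map over $Y$.

At $c=n$ we have a positive map on $X_1$ which equals $f$ on $\partial X_1$. Extend it by $f$ over $X\setminus X_1\subset C$. The result is positive and is carried by the final decomposition. By Lemma~\ref{lem:tube}, it is homotopic to $f$ rel the complement of $\intr X_1$.
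\end{proof}

\subsection{Consequences}

\begin{theorem}\label{thm:closed}
Let $f\colon M\to N$ be a map between closed, connected, oriented PL manifolds of dimension $n\ge3$. If $\deg f\ge n\,[\pi_1N:f_*\pi_1M]$, then $f$ is homotopic to a PL branched covering.
\end{theorem}

\begin{proof}
Lift $f$ to the finite cover of $N$ corresponding to $f_*\pi_1M$. The lift is onto on $\pi_1$ and has degree at least $n$. Apply Theorem~\ref{thm:relative} and project back to $N$.
\end{proof}

\begin{cor}\label{cor:torus}
Suppose that there is a map $T^n\to N$ of nonzero degree which is not injective on $\pi_1$. Then there is a branched covering $T^n\to N$. If $N$ is smooth, it is therefore quasiregularly elliptic.
\end{cor}

\begin{proof}
We may take the degree positive; it is a multiple of the index of the image of $\pi_1$. Choose a prime $p\ge n$ and a homomorphism $\pi_1T^n\to\ZZ/p$ which is nonzero on the kernel of the map. Passing to the corresponding cover of $T^n$ multiplies the degree by $p$ and keeps the same image in $\pi_1N$. So Theorem~\ref{thm:closed} applies. The composition $\RR^n\to T^n\to N$ has bounded length distortion.
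\end{proof}

For the next section we need a version in which no collar is given.

\begin{cor}\label{cor:nocollar}
Let $X$ be a compact connected triangulated $n$-manifold in which $k$ of the $n$-simplices meet $\partial X$. Let $f\colon X\to N$ be simplicial, nondegenerate and onto on $\pi_1$, with degree at least $n+k$ at every point of $N\setminus f(\partial X)$. Then $f$ is homotopic rel $\partial X$ to a positive map.
\end{cor}

\begin{proof}
Replace each $n$-simplex $\sigma$ whose orientation is reversed by a copy of $N\setminus\intr f(\sigma)$, glued in by $f|\partial\sigma$. The result is the interior connected sum of $X$ with copies of $N$, and it has an evident positive map to $N$. A thin collar of its boundary meets at most $k$ of the simplices and their replacements, and each of these is embedded by the map. So $f|\partial X$ extends to a positive map $p$ on a collar which is at most $k$-to-one.

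After a homotopy rel $\partial X$, we may assume that $f$ equals $p$ on a collar $C$ in $X$. Removing $C$ lowers the degree at a general point by at most $k$. Now apply Theorem~\ref{thm:relative}.
\end{proof}

\section{Maps from Euclidean space}
\label{sec:elliptic}

Now $N$ is a closed, simply connected, oriented Riemannian manifold of dimension $n\ge3$, with the PL structure of a smooth triangulation. An \emph{$r$-cube} is an integer translate of $[0,r]^n$, where $r$ is a positive integer.

\subsection{Uniformly positive degree}

\begin{theorem}\label{thm:uniform}
Suppose that there are a Lipschitz map $f\colon\RR^n\to N$ and constants $c,C>0$ such that
\begin{equation}\label{eq:uniform}
\int_Qf^*\vol_N\ge cr^n-Cr^{n-1}
\end{equation}
for every $r$ and every $r$-cube $Q$. Then there is a map $\RR^n\to N$ of bounded length distortion.
\end{theorem}

\begin{proof}
We first approximate $f$ by a map with finitely many local forms. Subdivide the unit grid into small congruent cubes. Send each vertex to a point near its image under $f$, taken from a fixed finite subset of $N$. Proceed by induction over the faces of the grid. Up to translation, only finitely many maps occur on the boundaries of $j$-faces, and each is nondegenerate with image in a small open ball of $N$. For each of them choose, once and for all, a nondegenerate extension in that ball.

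If the grid and the finite set are fine enough, this gives a nondegenerate map $f_1$ as close to $f$ as we wish. It has finitely many restrictions to small cubes, up to translation. In particular it is Lipschitz, and so is the geodesic homotopy from $f$ to $f_1$. By Stokes' theorem, $f_1$ satisfies \eqref{eq:uniform} with a larger $C$.

Choose one triangulation $K$ of $N$ for which all these restrictions are simplicial, with the faces of the cubes as subcomplexes. The triangulations of the small cubes agree on common faces, because on each face the open simplices are the components of the preimages of the open simplices of $K$. In an $r$-cube $Q$, the number of simplices meeting $\partial Q$ is then $O(r^{n-1})$, uniformly in $Q$.

The degree of $f_1|Q$ is constant on each open $n$-simplex of $K$. It changes by $O(r^{n-1})$ across an $(n-1)$-simplex, since only the simplices of $\partial Q$ contribute to the change. Its average over $N$ is bounded below by \eqref{eq:uniform}. As $K$ is fixed, the degree is everywhere at least
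\[
cr^n/\vol(N)-O(r^{n-1}).
\]
So we can fix $r$ such that Corollary~\ref{cor:nocollar} applies to every $r$-cube.

Tile $\RR^n$ by $r$-cubes. Up to translation, $f_1$ has finitely many restrictions to the tiles. Replace each by one positive map with the same boundary values. These maps fit together continuously. Since only finitely many positive PL maps are used, the resulting map is Lipschitz and its Jacobian is bounded below by a positive constant almost everywhere.
\end{proof}

\subsection{Formal manifolds}

Fix a real minimal model $\mu\colon\mathcal M\to\Omega^*(N)$, and generators for $\mathcal M$. Say that a homomorphism from $\mathcal M$ to an algebra of differential forms is \emph{bounded by $L$} if it sends the generators of degree at most $n$ to forms of supremum norm at most $L$. We use the following special case of the shadowing principle.

\begin{theorem}[Manin~{\cite[Theorem 4.1]{Ma}}]\label{thm:shadow}
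For each $L$ there is a constant $L'$ with the following property. Let $X$ be any finite $n$-dimensional simplicial complex with the standard metric on its simplices. Let $\varphi\colon\mathcal M\to\Omega^*(X)$ be a homomorphism of differential graded algebras which is bounded by $L$ and is homotopic to $h^*\mu$ for some map $h\colon X\to N$. Then there are an $L'$-Lipschitz map $g\colon X\to N$ and a homotopy $\Phi\colon\mathcal M\to\Omega^*(X\times I)$ from $\varphi$ to $g^*\mu$ which is bounded by $L'$.
\end{theorem}

\begin{theorem}\label{thm:elliptic}
For a closed, simply connected, formal manifold $N$ of dimension $n\ge3$, the following are equivalent:
\begin{enumerate}
\item $N$ is quasiregularly elliptic;
\item $N$ is elliptic;
\item $N$ receives a map of bounded length distortion from $\RR^n$;
\item $H^*(N;\RR)$ embeds in $\bigwedge^*\RR^n$.
\end{enumerate}
\end{theorem}

\begin{proof}
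The definitions show that (3) implies (1) and (2). That (1) implies (4) is proved in~\cite{HP}, and that (2) implies (4) is proved in~\cite{BGM}. It remains to deduce (3) from (4).

By formality there is a quasi-isomorphism $\mathcal M\to H^*(N;\RR)$. Composing it with the embedding gives a homomorphism $\varphi$ from $\mathcal M$ to the forms on $\RR^n$ with constant coefficients. Choose a cocycle $\omega\in\mathcal M$ with $\mu(\omega)=\vol_N+d\eta$. Then $\varphi(\omega)=c\,dx_1\wedge\dots\wedge dx_n$ with $c\ne0$, and after a reflection $c>0$.

Let $X_j=[-j,j]^n$, with a fixed periodic triangulation of the unit grid. Its standard metric is bi-Lipschitz to the Euclidean one, uniformly in $j$. So $\varphi$ is bounded on $X_j$ independently of $j$. Since $X_j$ is contractible, $\varphi$ is homotopic there to the homomorphism induced by a constant map. Theorem~\ref{thm:shadow} gives uniformly Lipschitz maps $g_j\colon X_j\to N$ and uniformly bounded homotopies $\Phi_j$. Integrating $\Phi_j(\omega)$ over $I$, and subtracting $g_j^*\eta$, we find uniformly bounded forms $\beta_j$ with
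\[
g_j^*\vol_N=c\,dx_1\wedge\dots\wedge dx_n+d\beta_j.
\]
By Stokes' theorem, $g_j$ satisfies \eqref{eq:uniform} on every $r$-cube in $X_j$, with $C$ independent of $j$.

A subsequence of the $g_j$ converges locally uniformly to a Lipschitz map $f\colon\RR^n\to N$. On a fixed cube $Q$ the integrals of $g_j^*\vol_N$ converge to that of $f^*\vol_N$, because the geodesic homotopy from $g_j|\partial Q$ to $f|\partial Q$ has volume tending to zero. So $f$ satisfies \eqref{eq:uniform}, and Theorem~\ref{thm:uniform} gives (3).
\end{proof}

\begin{cor}\label{cor:examples}
A closed simply connected $5$-manifold is quasiregularly elliptic if and only if $b_2\le4$. All simply connected compact symmetric spaces and all simply connected rational homology spheres are quasiregularly elliptic.
\end{cor}

\begin{proof}
Closed simply connected manifolds of dimension at most 6 are formal~\cite{Mi}. In dimension 5 we have $H^4(N;\RR)=0$, so an embedding sends $H^2$ to a space of 2-forms whose products all vanish. Such forms are decomposable, and their planes meet pairwise. Hence the planes all contain one line or all lie in one 3-space, and $b_2\le4$. Conversely, if $b_2\le4$, send a basis of $H^2$ to the forms $dx_5\wedge dx_i$ with $1\le i\le b_2$, and send the dual basis of $H^3$ to their Hodge duals. This defines an embedding.

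On a compact symmetric space the harmonic forms are the parallel forms. They form a subalgebra, so the space is formal, and evaluation at a point gives the embedding. A rational homology sphere is formal and clearly satisfies \eqref{eq:emb}. The one case of dimension two, $S^2$, is classical.
\end{proof}

\end{document}
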